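# KPZ fluctuations of the phase interface from Glauber+Kawasaki interacting particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider particles on a two-dimensional lattice which are stirred rapidly, and are created and annihilated at finite-range attractive rates with two stable densities. On a cylinder of circumference $N$, with stirring speed $N^2$ and reaction speed $K=N^{4/3}$, we prove that the height of the interface between the two densities converges to the Cole–Hopf solution of the KPZ equation. The coefficients are explicit in terms of the travelling wave. For balanced rates the limit is the additive stochastic heat equation. No invariant measure is used. The main tool is a second-order Boltzmann–Gibbs principle out of equilibrium, proved by induction on scales from total variation estimates for the effect of a single particle.

## 1. Introduction

El Kettani, Funaki, Hilhorst, Park and Sethuraman [EFHPS] derive motion by mean curvature from a particle system with a fast conservative part and a slower bistable reaction. Their work belongs to the programme, discussed by Spohn [Sp], of obtaining the laws of phase boundaries from short-range dynamics in the bulk. Beyond the law of large numbers, the central prediction in two dimensions is that a moving phase boundary fluctuates according to the Kardar–Parisi–Zhang equation [KPZ]. We prove this prediction for Glauber+Kawasaki dynamics, the basic model of the programme.

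### 1.1. Bistable fronts and the KPZ equation

For bistable $f$, the equation $\partial_tu=\Delta u+f(u)$ has a planar wave $q(y-vt)$. A slightly curved front moves with normal velocity $v$ plus its curvature. For a graph $y=H$ of small slope, perturbed by noise and seen in a moving frame, this suggests
$$\partial_\tau H=\partial_\theta^2H+\tfrac v2(\partial_\theta H)^2+\sigma\dot W,\tag{1.1}$$
where $\dot W$ is space-time white noise. Put $\lambda=v/2$. If $v\ne0$, the Cole–Hopf solution of (1.1) is $H=\lambda^{-1}\log Z$, where $Z$ solves the Itô equation
$$\partial_\tau Z=\partial_\theta^2Z+\lambda\sigma Z\dot W.\tag{1.2}$$

### 1.2. The particle system, its scaling and the main result

We take the width of the interface as the unit of length and write $\varepsilon$ for the lattice spacing. The noise acting on the interface has strength $\varepsilon$. The nonlinearity in (1.1) therefore becomes visible at length $\varepsilon^{-2}$ and time $\varepsilon^{-4}$, where the height fluctuates by as much as the width. In the usual notation $N^2L_K+KL_G$ for the generator, this means $N=\varepsilon^{-3}$ and $K=N^{4/3}$. Theorem 2.1 proves convergence to (1.1) on this scale.

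### 1.3. Probabilistic and PDE arguments

The only PDE input is the linear stability of the wave. The difficulty is probabilistic. In each unit of time the height receives a configuration-dependent drift of order $\varepsilon^2$, and over time $\varepsilon^{-4}$ this drift must be identified to accuracy $o(\varepsilon^4)$.

We show that reflection-even local observables of the front forget the initial state at rate $t^{-1/2}$. Three facts are combined.

- Under a coupling, opposite discrepancies annihilate. Two systems with close heights soon differ at few sites.
- The effect of one discrepancy on the law at time $t$ is of order at most $\varepsilon t^{-3/4}$ in total variation, up to logarithms.
- A small slope can be imitated by a weak external field. By Girsanov's formula and symmetry, its effect on an even observable is quadratic.

The second fact and the forgetting estimate are proved together, each at one scale giving the other at the next.

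### 1.4. Relation to earlier work

The model is due to De Masi, Ferrari and Lebowitz [DFL]. Mean curvature flow was derived from it in [Bo, KS] when $K$ is at most a small power of $N$, and in [FT] for logarithmic $K$. The zero-range version is treated in [EFHPS], and the constant-speed limit for unbalanced rates in [FMST].

The closest fluctuation result is that of Funaki, Landim and Sethuraman [FLS]. They obtain a Gaussian limit for a flat balanced interface when $K=O(\sqrt{\log N})$, and raise the possibility of nonlinear limits when $K$ is a power of $N$; see also [Fu]. For noisy reaction-diffusion equations, (1.1) is derived formally in [RRC] and discussed as an open problem in [RW].

Rigorous derivations of KPZ, such as [BG, GJ, HQ, Ya], start from a height function or a one-dimensional conservative system. Yang [Ya] also treats unknown invariant measures. Here the height is a collective variable of a two-dimensional system with no conservation law.

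Several ideas are borrowed. Second-order Boltzmann–Gibbs principles originate, in equilibrium, with Gonçalves and Jara [GJ]. The last step of our proof follows Bertini and Giacomin [BG]. Branching duality comes from [DFL], and steering one copy towards another by a change of measure is the idea of asymptotic coupling [Ha]. Two-species annihilation is studied in [BL].

Our theorem concerns exclusion, rather than zero-range, dynamics. It requires attractive rates and a front moving along a lattice axis. It does not reach fixed microscopic rates, that is, $K\asymp N^2$.

### 1.5. Outline of the paper

Section 2 states the main theorem and deduces it from Theorems 2.2 and 2.3. Section 3 gives estimates on the scale of the interface width, and Section 4 gives the coupling estimates. Section 5 proves the Boltzmann–Gibbs principle and Theorem 2.2. Section 6 proves Theorem 2.3.

## 2. Model and main results

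### 2.1. Glauber+Kawasaki processes

Let $\varepsilon=1/n$ with $n$ a large integer, and put $\mathfrak l=\log n$. Sites $z=(x,y)$ range over
$$\Lambda=\mathbb X\times(\varepsilon\mathbb Z\cap[-\varepsilon^{-6},\varepsilon^{-6}]),\qquad \mathbb X=\varepsilon\mathbb Z/\varepsilon^{-2}\mathbb Z .$$
The process $\eta_t\in\{0,1\}^\Lambda$ has generator
$$\mathcal LF(\eta)=\varepsilon^{-2}\sum_{\{z,z'\}:\,z\sim z'}\{F(\eta^{z,z'})-F(\eta)\}+\sum_zc(\tau_z\eta)\{F(\eta^z)-F(\eta)\}.$$
Here $\eta^{z,z'}$ denotes an exchange, $\eta^z$ a flip, and $\tau_z$ a translation. The rate is $c=(1-\eta_0)c^++\eta_0c^-$, where $c^\pm$ are fixed functions of finitely many neighbours of the origin. We write $P_t$ for the semigroup and $\mathcal F_t$ for the filtration.

A function of configurations is identified with its multilinear extension, which is its expectation under product measures. Let $G=(1-\eta_0)c^+-\eta_0c^-$. Let $f(\rho)$ and $\hat c(\rho)$ be the values of $G$ and $c$ at constant density $\rho$. We assume the following.

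- **(AT)** The functions $c^\pm$ are strictly positive, $c^+$ is nondecreasing, and $c^-$ is nonincreasing.
- **(SY)** They are invariant under both coordinate reflections.
- **(BS)** The function $f$ has exactly three zeros $\alpha_-<\alpha_*<\alpha_+$ in $[0,1]$, with $f'(\alpha_\pm)<0<f'(\alpha_*)$.

An example is $c^\pm=\prod_{e=\pm e_1}(1\pm\beta(2\eta_e-1))$ with $1/2<\beta<1$, from [DFL]. Adding a small constant to $c^+$ makes it unbalanced.

Within the interaction range of the two ends of $\Lambda$, we use the constant rates $c^+=|f'(\alpha)|\alpha$ and $c^-=|f'(\alpha)|(1-\alpha)$, with $\alpha=\alpha_-$ at the top and $\alpha=\alpha_+$ at the bottom. This choice is only a convenience. By finite speed of propagation, the ends are not felt at the front in time $O(\varepsilon^{-4})$.

We use the following facts from [FM, Sa]. There is a wave
$$q''+vq'+f(q)=0,\qquad q(\mp\infty)=\alpha_\pm,\qquad q'<0 .$$
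The functions $q'$ and
$$p(y)=-q'(y)e^{vy}\Big/\int q'^2e^{vy}\,dy$$
decay exponentially together with their derivatives. The operator $\mathsf A=\partial_y^2+v\partial_y+f'(q)$ satisfies $\mathsf A^*p=0$ and
$$\Big\|e^{t\mathsf A}\omega+q'\int p\,\omega\Big\|_\infty\le Ce^{-ct}\|\omega\|_\infty .\tag{2.1}$$
Integration by parts and the identity $\mathsf Aq''=-f''(q)q'^2$ give
$$\int pq'=-1,\qquad\int pq''=\lambda,\qquad\int pf''(q)q'^2=0.\tag{2.2}$$
Set
$$\sigma^2=\int\{\hat c(q)p^2+2q(1-q)p'^2\}\,dy.\tag{2.3}$$

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_k$ for unnormalized sums, and $\int dx$ for $\varepsilon\sum_{x\in\mathbb X}$. Let $\Delta_\varepsilon$ be the lattice Laplacian on $\Lambda$, and let $S_t$ be the heat semigroup on $\mathbb X$. Both have jump rate $\varepsilon^{-2}$ per edge.

**Good configurations.** Put $w(r)=\varepsilon r^{1/2}+\varepsilon^{1.98}r$. The first term dominates for $r\le\varepsilon^{-1.96}$. We say that $\eta\in\mathcal G(A)$ if there is a function $g$ on $\mathbb X$, with $|g|\le A\varepsilon^{-5}$, such that
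$$\Big|\sum_{z\in B}\{\eta_z-q(y-g(x))\}\Big|\le\mathfrak l^A|\partial B|,\tag{G1}$$
$$|g(x)-g(x')|\le\mathfrak l^Aw(1+|x-x'|).\tag{G2}$$
Here $B$ is any lattice rectangle with sides at most $1$, and $|\partial B|$ is its perimeter in lattice steps. We call $\eta$ *good* if it lies in $\mathcal G(A)$ for an $A$ independent of $\varepsilon$.

**Height.** The height $h(\eta)(x)$ is the solution $h\in[-\varepsilon^{-6}/2,\varepsilon^{-6}/2]$ of
$$\varepsilon\sum_{x',y}S_1(x,x')\,p(y-h)\,\{\eta_{(x',y)}-q(y-h)\}=0.\tag{2.4}$$
We set it to $0$ if there is no unique solution. For good $\eta$, summation by parts shows that the left side equals $\int p(y)\{q(y+h-g(x))-q(y)\}dy$ up to $O(\mathfrak l^{A+C}\varepsilon)$, and likewise for its derivative. So the solution is unique and is within $O(\mathfrak l^{A+C}\varepsilon)$ of $g(x)$. We write $h_t=h(\eta_t)$.

### 2.2. Main results

Let $\mathbb T=\mathbb R/\mathbb Z$.

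**Theorem 2.1.** *Assume* (AT), (SY) *and* (BS). *Suppose that $\mathbb P(\eta_0\in\mathcal G(A))\to1$ for some $A$, and that $h_0(\varepsilon^{-2}\cdot)$ converges in law in $C(\mathbb T)$ to $H_0$. There are constants $v_\varepsilon=v+O(\mathfrak l^C\varepsilon^2)$ such that*
$$H^\varepsilon(\tau,\theta)=h_{\varepsilon^{-4}\tau}(\varepsilon^{-2}\theta)-v_\varepsilon\varepsilon^{-4}\tau,$$
*interpolated linearly from lattice points and integer times, converges in law in $C([0,\infty)\times\mathbb T)$ to the solution of* (1.1) *with initial value $H_0$ and with $\sigma$ given by* (2.3). *This is the Cole–Hopf solution when $v\neq0$.*

*Moreover, there is an $A'$ such that, for each $\tau$, with probability tending to one,* (G1) *holds with $g=h_t$ and exponent $A'$ at all integer times $t\le\varepsilon^{-4}\tau$.*

The hypotheses hold for independent occupations with means $q(y-H_0(\varepsilon^2x))$ when, for instance, $H_0$ is $\frac12$-Hölder or a Brownian bridge.

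**Conventions.** We write $X\lesssim Y$, or $X=O_*(Y)$, if for every $D$ there is a $C$ such that $|X|\le\mathfrak l^CY$ outside an event of probability $O(\varepsilon^D)$. A quantity is *negligible* if it can be made $O(\varepsilon^D)$ for any $D$ by enlarging the logarithmic exponents in the statement. An event holds *w.o.p.* if its complement has negligible probability.

Exponents may depend on the exponent $A$ of the initial configuration and on exponents in the hypotheses. They are otherwise uniform. An exponent is *universal* if it does not depend on $A$. Every induction that enlarges exponents has a number of steps independent of $\varepsilon$. Variables that are bounded w.o.p. are truncated before Azuma's or Hoeffding's inequality is applied. This changes their means negligibly.

Fix
$$M=\lfloor\varepsilon^{-1/12000}\rfloor,\qquad L_*=M^{22800}\sim\varepsilon^{-1.9},\qquad T_*=L_*^2,\qquad\psi(L)=\varepsilon\sqrt L .$$
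The number $\psi(L)$ is the size of height fluctuations at length $L$, and $\psi_*:=\psi(L_*)\sim M^{-600}$.

Let $\mathcal M_t(z)$ be the martingale part of $\eta_t(z)$. The predictable bracket of $\int\langle\phi_s,d\mathcal M_s\rangle$ grows at rate
$$\sum_zc(\tau_z\eta)\phi_z^2+\varepsilon^{-2}\sum_{z\sim z'}(\eta_z-\eta_{z'})^2(\phi_z-\phi_{z'})^2.\tag{2.5}$$
For integers $k$ and $t$, define
$$\mathfrak m_k(x)=\int_k^{k+1}\varepsilon\sum_{x',y}S_{k+2-s}(x,x')\,p\big(y-h_k(x)-v(s-k)\big)\,d\mathcal M_s(x',y),\qquad
\mathfrak N_t=\sum_{k<t}S_{t-1-k}\mathfrak m_k .$$
By (2.5) and Minkowski's inequality, for $\mathcal F_k$-measurable $\phi$, the brackets satisfy
$$\langle\mathfrak m_k(x)\rangle\le C\varepsilon^2,\qquad\Big\langle\int\phi\,\mathfrak m_k\,dx\Big\rangle\le C\varepsilon^2\int\phi^2dx.\tag{2.6}$$
The jumps are at most $C\varepsilon^2$ and $C\varepsilon^2\|\phi\|_\infty$ respectively.

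**Theorem 2.2.** *Let $\eta_0$ be good. Then $\eta_t$ is good w.o.p. for $t\le T_*$, and at integer times*
$$h_t=S_th_0+\bar vt+\mathfrak N_t+O_*(\varepsilon^{4/3}t^{1/4}+M^{41}\varepsilon^2t^{1/2}),\tag{2.7}$$
*where $\bar v=v+O_*(\varepsilon^2)$ is a constant. If moreover*
$$|h_0(x)-h_0(x')|\le\mathfrak l^{A'}w(L_*+|x-x'|),\tag{2.8}$$
*then w.o.p. $\eta_{T_*}$ satisfies* (G1) *and* (G2) *with $g=h_{T_*}$ and exponent $A'+C$, where $C$ is universal.*

**Theorem 2.3.** *There is a constant $v_\varepsilon=v+O_*(\varepsilon^2)$ such that, for good $\eta_0$, w.o.p.*
$$e^{\lambda(h_{T_*}-v_\varepsilon T_*)}=(S_{T_*}e^{\lambda h_0})\{1+\lambda(\mathfrak N_{T_*}+\mathfrak e+\mathfrak d)\}.$$
*The term $\mathfrak d$ is determined by $\eta_0$, and $\mathfrak d\lesssim\varepsilon^{1/6}\psi_*^2$. The term $\mathfrak e$ has mean zero, and $\mathfrak e\lesssim M^{41}\psi_*^2$. Its covariances are negligible at distances beyond $L_*\mathfrak l^C$. When $v=0$ the identity reads $h_{T_*}-v_\varepsilon T_*=S_{T_*}h_0+\mathfrak N_{T_*}+\mathfrak e+\mathfrak d$.*

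### 2.3. Proof of Theorem 2.1

Suppose $v\ne0$. Write $T=T_*$ and $W_j=e^{\lambda(h_{jT}-v_\varepsilon jT)}$. Since $\varepsilon^4T=\psi_*^4$, a bounded macroscopic time consists of $O(\psi_*^{-4})$ blocks of length $T$. Fix $\Gamma$, and stop at the first $j$ for which $\|\log W_j\|_\infty>\Gamma$ or $\eta_{jT}\notin\mathcal G(A_1)$. Up to that time, Theorem 2.3 gives
$$W_J=S_{JT}W_0+\lambda\sum_{j<J}S_{(J-1-j)T}\big[(S_TW_j)(\mathfrak N^{(j)}+\mathfrak e_j+\mathfrak d_j)\big]=:S_{JT}W_0+I_J+E_J+D_J .$$

For two points $(J,x)$ and $(J',x')$, put
$$\varrho=\varepsilon^2(L_*+|x-x'|)+\psi_*^2|J-J'|^{1/2}.$$
By (2.6) and the $L^2$ estimates for the heat kernel, the increment of $I$ between these points is the terminal value of a martingale with bracket at most $C_\Gamma\varrho$ and jumps at most $C_\Gamma\varepsilon^2$. We also have
$$\|S_{iT}(x,\cdot)-S_{i'T}(x',\cdot)\|_1\le C\Big(\frac{|x-x'|}{L_*\sqrt i}+\frac{i'-i}{i}\Big),\qquad 1\le i\le i'.$$
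By Azuma's inequality, the increment of $E$ is therefore $O_*(M^{41}\varrho)$. Summing absolute values gives $D_J\lesssim\varepsilon^{1/6}\psi_*^{-2}\sim\varepsilon^{1/15}$, with spatial increments $O_*(\varepsilon^{1/15}\varrho)$.

Now $M^{41}\varepsilon^2r$ is smaller than $w(r)$ by a power of $\varepsilon$. Applying Freedman's inequality to $I$, we see that $h_{JT}$ satisfies (2.8) with $A'$ independent of $A_1$ and $\Gamma$. By Theorem 2.2, if $A_1$ is large, then with probability tending to one the second stopping condition is never met.

The covariance bound gives
$$\mathbb E\,E_J(x)^2\lesssim M^{82}\psi_*^4\sum_{i\le J}i^{-1/2}\lesssim M^{82}\psi_*^2 .$$
Apply Chebyshev's inequality on a grid of macroscopic mesh $M^{-42}$ in space and $M^{-84}$ in time, and use the increment bound between grid points. This shows that $E\to0$ uniformly in probability.

The Burkholder inequality and Kolmogorov's criterion give tightness of $I$ on the grid of mesh $(T,L_*)$. By (2.7), the recentred height oscillates by $O_*(\psi_*)$ within a cell. The stopped process $W$ is therefore tight, with continuous limits.

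Let $\phi\in C^\infty(\mathbb T)$. Up to a total error tending to zero, the increments of $\varepsilon^2\int\phi(\varepsilon^2x)W_j\,dx$ are
$$\psi_*^4\,\varepsilon^2\!\int\phi''(\varepsilon^2x)W_j\,dx+\lambda\varepsilon^2\!\int\phi(\varepsilon^2x)(S_TW_j)\,\mathfrak N^{(j)}dx .$$
By Lemma 3.4(b) below, the last term has conditional variance $\psi_*^4\{\lambda^2\sigma^2\int_{\mathbb T}\phi^2W_j^2+o(1)\}$. By (2.6), its fourth moment is $O(\psi_*^8)$. Hence, for every limit $Z$ and until $\|\log Z\|_\infty$ reaches $\Gamma$,
$$\int Z_\tau\phi-\int_0^\tau\!\!\int Z\phi''\quad\text{is a martingale with bracket}\quad\lambda^2\sigma^2\int_0^\tau\!\!\int Z^2\phi^2 .$$

This martingale problem characterizes the law of (1.2), as in [BG]. The solution from positive continuous data is continuous and strictly positive [Mu, GP], so we may let $\Gamma\to\infty$. The statement about (G1) follows from Theorem 2.2 on each block.

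If $v=0$, take $W_j=h_{jT}-v_\varepsilon jT$ and omit the factors $\lambda S_TW_j$. The limiting bracket is then $\sigma^2\tau\int\phi^2$. ∎

## 3. A priori estimates on the scale of the interface width

We use two graphical constructions.

In the *stirring construction*, each edge exchanges its contents at rate $\varepsilon^{-2}$, and Glauber marks arrive at a constant rate. Traced backwards, the sites on which a local function depends form a branching system of stirring lines, called the dual.

In the *basic coupling*, particles attempt jumps along directed edges at rate $\varepsilon^{-2}$, and births and deaths are decided by common uniform variables. By (AT), this coupling preserves order. A *discrepancy* is a site where two configurations differ, and $|\eta-\eta'|$ is the number of discrepancies. Couplings are basic unless stated otherwise.

In expectation, duals and discrepancies are dominated by a branching random walk, with kernel at most $e^{Ct-|z-z'|}$. Thus influence over distances beyond $Ct+\mathfrak l^2$ is negligible. We call this *finite speed*. We discard negligible tails of test functions without comment. By Poisson summation, Riemann sums of the smooth decaying functions below equal their integrals up to negligible errors.

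### 3.1. The linearized flow

Given $y_0$, put $q_t=q(y-y_0-vt)$, $p_t=p(y-y_0-vt)$ and $\omega_t=\eta_t-q_t$. Then
$$d\omega_t=\{(\Delta_\varepsilon+f'(q_t))\omega_t+\hat G_t+e_t\}dt+d\mathcal M_t,\tag{3.1}$$
where $e_t=\Delta_\varepsilon q_t-q_t''=O(\varepsilon^2)$ is deterministic and
$$\hat G_t(z)=G(\tau_z\eta_t)-f(q_t)-f'(q_t)\omega_t(z).$$
On the boundary rows $\hat G$ is negligible, by our choice of rates there. Let $Q_{s,t}$ be the flow of $\Delta_\varepsilon+f'(q_t)$, and put $\pi_s\omega(x)=\varepsilon\sum_yp_s(y)\omega(x,y)$.

**Lemma 3.1.** *For $0\le t-s\lesssim1$,*
$$\|Q_{s,t}\omega+q_t'\,S_{t-s}\pi_s\omega\|_\infty\le(Ce^{-c(t-s)}+\varepsilon)\|\omega\|_\infty .$$

*Proof.* The flow is the tensor product of $S$ with a one-dimensional flow, and we consider the latter. The function $q_t'$ solves its equation, and $p_t$ solves the adjoint equation, up to $O(\varepsilon^2)$. Over a fixed time, the local limit theorem and Duhamel's formula show that its kernel converges in $L^1$ to the continuum kernel, uniformly in the starting point away from the ends. Near the ends the potential is negative.

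By (2.1), over a large fixed time the flow contracts $\ker\pi_s$ by a factor $1/2$. It preserves the splitting $\mathbb Rq_s'\oplus\ker\pi_s$, and the coefficient of $q_s'$, up to $O(\varepsilon^2)$. Iterating gives the claim. ∎

Put $a_t=S_1\pi_t\omega_t$, and define $\tilde a_t$ in the same way with $p'-\lambda p$ in place of $p$. Suppose that $\eta_t$ is good and that $d=h_t(x)-y_0-vt$ is small. Put $\delta=\varepsilon+|d|$. Expanding (2.4) and using (2.2) gives
$$a_t-d(\tilde a_t+\lambda a_t)-d+\tfrac\lambda2d^2=O_*(\delta^3).$$
Therefore
$$d=a_t+O_*(\delta^2),\qquad\frac{e^{\lambda d}-1}{\lambda}=a_t-a_t\tilde a_t+O_*(\delta^3).\tag{3.2}$$
For $\lambda=0$ the last fraction means $d$.

### 3.2. Comparison with the discrete PDE

Let $U_t\in[0,1]^\Lambda$ solve $\partial_tU(z)=\Delta_\varepsilon U(z)+G(\tau_zU)$ with $U_0=u$. Let $\mathbb E_u$ refer to the product initial law with means $u$. This includes deterministic initial configurations.

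**Lemma 3.2.** *Let $\Phi$ be a fixed local function and let $t\le1$.*

(a) *Both $\mathbb E_u\Phi(\tau_z\eta_t)-\Phi(\tau_zU_t)$ and, off the boundary rows, $G(\tau_zU_t)-f(U_t(z))$ are $O_*(\varepsilon^2/(\varepsilon^2+t))$.*

(b) *If $u=\eta$ is good, then $U_t(z)-q(y-h(x)-vt)\lesssim\varepsilon/\sqrt{\varepsilon^2+t}$.*

(c) *Let $\phi$ be supported in $|y|\le\varepsilon^{-6}/2$. Let $\mathcal C(u)$ be either*
$$\sum_z\phi_z\{\mathbb E_uG(\tau_z\eta_1)-f(U_1(z))\}\qquad\text{or}\qquad\langle\phi,\mathbb E_u\eta_1-U_1\rangle .$$
*Then $\partial\mathcal C/\partial u_z\lesssim\varepsilon^2\|\phi\|_\infty$. This derivative is negligible beyond distance $\mathfrak l^2$ from the support of $\phi$.*

*Proof.* For multilinear $F$,
$$F(u^{z,z'})-F(u)=(u_{z'}-u_z)(\partial_z-\partial_{z'})F-(u_z-u_{z'})^2\partial_z\partial_{z'}F .$$
The flip term of $\mathcal LF$ at $z$ is $G(\tau_z\eta)\partial_zF$. Put $F_s=P_sF$ and differentiate $F_{t-s}(U_s)$. We obtain
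$$\mathbb E_uF(\eta_t)-F(U_t)=\int_0^t\Big\{-\varepsilon^{-2}\sum_{z\sim z'}(U_s(z)-U_s(z'))^2\,\partial_z\partial_{z'}F_{t-s}(U_s)+\sum_z\mathrm{Cov}_{U_s}(G\circ\tau_z,\partial_zF_{t-s})\Big\}ds.\tag{3.3}$$

Call two distinct sites *close* if they are neighbours or lie within the interaction range. Each covariance in (3.3) is a finite sum of local polynomials in $U_s$, multiplied by mixed derivatives of $F_{t-s}$ that involve a close pair.

Take $F=\Phi\circ\tau_z$, with dual $\mathcal A_s$. A mixed derivative of $F_s$ in a bounded set of sites is at most $C$ times the probability that $\mathcal A_s$ contains that set. By the negative correlation inequality for symmetric exclusion [Li, Ch. VIII], two stirring lines are close after time $s$ with probability at most $C\varepsilon^2/(\varepsilon^2+s)$, from any starting points. The size of $\mathcal A_s$ is dominated by a branching process with all moments. Decomposing at the last branching time gives
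$$\mathbb E\big[|\mathcal A_s|\cdot\#\{\text{close pairs in }\mathcal A_s\}\big]\lesssim\frac{\varepsilon^2}{\varepsilon^2+s}.\tag{3.4}$$

The source term of $U$ is bounded. Heat kernel estimates therefore give, for unnormalized differences,
$$\nabla U_s\lesssim\frac{\varepsilon}{\sqrt{\varepsilon^2+s}},\qquad\nabla^2U_s\lesssim\frac{\varepsilon^2}{\varepsilon^2+s}.\tag{3.5}$$
Inserting (3.4) and (3.5) in (3.3) proves the first bound in (a). By (SY), the linear term in the expansion of $G(\tau_zU)-f(U(z))$ consists of second differences. This proves the second bound.

For (b), summation by parts in (G1) shows that $e^{t\Delta_\varepsilon}(\eta-q(y-h(x)))\lesssim\varepsilon/\sqrt{\varepsilon^2+t}$. Near each point, compare $U$ with the flat wave at the local height, using (G2). Gronwall's inequality for the supremum over $z$ gives (b).

For (c), the derivative $\partial U_s/\partial u_z$ has bounded $\ell^1$ norm, and its differences obey (3.5) in $\ell^1$. Take $F=\sum_{z''}\phi_{z''}\Phi\circ\tau_{z''}$. By translation invariance and (3.4), each mixed derivative of $F_s$ involving a given close pair is $O_*(\|\phi\|_\infty\varepsilon^2/(\varepsilon^2+s))$. The same bound holds for the sum, over all close pairs, of the mixed derivatives that also involve one given site. Differentiating (3.3) and $G(\tau_zU_1)-f(U_1(z))$ now gives the bound. Its localization is finite speed. ∎

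### 3.3. Linearization of the particle system

Put $t_1=\lceil\mathfrak l^2\rceil$.

**Lemma 3.3.** *Let $\eta_0$ be good and let $t\lesssim1$.*

(a) *The configuration $\eta_t$ is good w.o.p., and $h_t-h_0-vt\lesssim\varepsilon$.*

(b) *Suppose $h_0(x_0)-y_0\lesssim\varepsilon^{2/3}$. For deterministic $\phi_s$ supported at horizontal distance $O_*(1)$ from $x_0$,*
$$\int_0^t\langle\phi_s,\hat G_s\rangle ds\lesssim\varepsilon^{1/3}\sup_s\|\phi_s\|_2+\varepsilon^{4/3}\sup_s\|\phi_s\|_1.\tag{3.6}$$
*If $t\ge t_1$ and $\phi$ has such a support, with $\|\phi\|_1\lesssim1$ and $\|\phi\|_2\lesssim\varepsilon$, then*
$$\langle\phi,\omega_t\rangle=-\langle\phi,q_t'S_{t-1}a_0\rangle+\int_0^t\langle Q^*_{s,t}\phi,d\mathcal M_s\rangle+O_*(\varepsilon^{4/3}).\tag{3.7}$$

(c) *If $h_0$ satisfies* (G2) *with exponent $A'$, then w.o.p. $\eta_{t_1}$ satisfies* (G1) *with $g=h_{t_1}$ and exponent $A'+C$, where $C$ is universal.*

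*Proof.* Let $\vartheta_0=\varepsilon^{2/3}$ and $\vartheta_1=\varepsilon^{4/3}$. Stop at the first multiple of $\vartheta_0$ at which (G1) fails for $g=h_0+vs$ and a large exponent $A_1$. We first prove (3.6) up to this time.

Let $s_i$ be the last multiple of $\vartheta_i$ before $s-\vartheta_i$, or $0$ if there is none. Write
$$\hat G_s=(\hat G_s-\mathbb E[\hat G_s|\mathcal F_{s_1}])+(\mathbb E[\hat G_s|\mathcal F_{s_1}]-\mathbb E[\hat G_s|\mathcal F_{s_0}])+\mathbb E[\hat G_s|\mathcal F_{s_0}].$$
By Lemma 3.2(a,b), the last term is $O_*(\varepsilon^{4/3}+\varepsilon^2/(\varepsilon^2+s))$. This gives the second term of (3.6).

The first bracket is bounded by $b_1=C$. The second is $O_*(b_0)$, with $b_0=\varepsilon^{2/3}$. To see this, use the mild equation from time $s_0$, whose reaction term is $O(\vartheta_0)$. Together with (2.5), it shows that $e^{(s-s_1)\Delta_\varepsilon}\eta_{s_1}$ is within $O_*(\varepsilon^{1/3})$ of $q_s$. Lemma 3.2(a) then gives the bound.

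Cut time into blocks of length $\vartheta_i$, and space into squares of side $\mathfrak l^3\sqrt{\vartheta_i}$. Condition on the start of the preceding block. Up to a negligible error, the contributions of nonadjacent squares depend on disjoint sets of marks. Apply Hoeffding's bound in space, and treat even and odd blocks as two martingales in time. The integral of the corresponding bracket is
$$\lesssim\big\{\vartheta_i^{-1}\,(\vartheta_ib_i)^2\,\vartheta_i\varepsilon^{-2}\sup_s\|\phi_s\|_2^2\big\}^{1/2}\lesssim\varepsilon^{1/3}\sup_s\|\phi_s\|_2 .$$
This proves (3.6) before stopping.

Now let $B$ be a rectangle as in (G1). Choose $y_0$ to be the initial height at one of its columns, and take $\phi_s=Q^*_{s,t}1_B$. Lemma 3.1 and heat kernel smoothing give $\|\phi_s\|_1\le C|B|$ and $\|\phi_s\|_2\le C|B|^{1/2}$. The energy identity bounds the integral of (2.5) by $C(1+t)|B|$.

In the mild form of (3.1), the initial term and the martingale are therefore $O_*(|\partial B|)$, with exponents independent of $A_1$. For the initial term, use Duhamel's formula around the heat flow and the smoothing bound in the proof of Lemma 3.2(b). The remaining terms are $O_*(\varepsilon^{1/3}|\partial B|)$. For large $A_1$, stopping thus has negligible probability. This proves (a) and (3.6).

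Near $x_0$ we have $Q_{0,1}\omega_0\lesssim\varepsilon^{2/3}$ and $\pi_1Q_{0,1}\omega_0=a_0+O(\varepsilon^2)$. Lemma 3.1 gives $Q_{0,t}\omega_0=-q_t'S_{t-1}a_0+O_*(\varepsilon^{4/3})$ for $t\ge t_1$. This proves (3.7).

At $t=t_1$, the calculation for $1_B$ gives (G1) locally, with a universal exponent, for $g=y_0+vt_1+S_{t_1-1}a_0$. By (3.2) and (3.7), $h_{t_1}$ differs from this $g$ by $(S_{t_1}-S_{t_1-1})a_0+O(\mathfrak l^C\varepsilon)$, with $C$ universal. This proves (c). ∎

### 3.4. One step of the height

Let $r(\eta)=\mathbb E_\eta h_1(0)-S_1h_0(0)-v$, and put $r_k(x)=r(\tau_{(x,0)}\eta_k)$. Define martingale differences $\mathfrak n_k$ by
$$h_{k+1}=S_1h_k+v+r_k+\mathfrak m_k+\mathfrak n_k.\tag{3.8}$$

**Lemma 3.4.** *Condition on $\mathcal F_k$, and suppose that $\eta_k$ is good.*

(a) *We have $r_k\lesssim\varepsilon^2$ and $\mathfrak n_k\lesssim\varepsilon^{4/3}$. Up to negligible errors, $\mathfrak n_k$ has dependence range $O_*(1)$.*

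(b) *If $\phi$ is bounded and has Lipschitz constant $o(1)$, then*
$$\mathbb E\Big(\int\phi\,\mathfrak m_k\,dx\Big)^2=\varepsilon^2\sigma^2\int\phi^2dx+o(1).$$

*Proof.* Take $k=0$ and $y_0=h_0(x)$. Test (3.1) against $\Theta_s=\varepsilon S_{2-s}(x,\cdot)p_s$, which solves the adjoint equation up to a smooth error of relative size $\varepsilon^2$. This gives
$$a_1(x)=S_1a_0(x)+\mathfrak m_0(x)+\int_0^1\langle\Theta_s,\hat G_s+e_s\rangle ds+O_*(\varepsilon^3).\tag{3.9}$$
The integral is $O_*(\varepsilon^{4/3})$ by (3.6), and its mean is $O_*(\varepsilon^2)$ by Lemma 3.2(a,b). Now (3.2) and finite speed give (a).

For (b), the integrand against $d\mathcal M_s$ is asymptotic to $\varepsilon^2\phi(x)p(y-h_0(x)-vs)$. Its horizontal gradient is of lower order than its vertical gradient. By Lemma 3.2(a,b), the means of the two coefficients in (2.5) may be replaced by $\hat c(q)$ and $2q(1-q)$. ∎

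## 4. Coupling estimates

A *strip* is the set of sites lying over a unit interval of $\mathbb X$.

### 4.1. Paths of good configurations

**Lemma 4.1.** *Any two good configurations $\xi,\xi'$ are joined by a chain of single flips through good configurations. In each strip, the number of flips is at most $C$ times the number of discrepancies there. The intermediate heights lie between $h(\xi)$ and $h(\xi')$, up to $O_*(\varepsilon)$.*

*Proof.* After enlarging $A$, we may take the reference curves $g,g'$ to be constant on strips. If $g-g'\lesssim\varepsilon$, flip the discrepancies in lexicographic order. Every rectangle then splits into boundedly many rectangles on which the configuration equals $\xi$ or $\xi'$. So the chain is good.

In general, put
$$g_k=g+\mathrm{sign}(g'-g)\min\{k\varepsilon,(|g'-g|-\mathfrak l^{A+1}\varepsilon)_+\}.$$
These curves satisfy (G2) up to a constant factor. Where $g'>g$, obtain $\xi_k$ by filling each empty site of $\xi$ independently with probability
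$$\varpi=\frac{q(y-g_k)-q(y-g)}{1-q(y-g)},$$
monotonically in $k$. Where $g'<g$, remove particles in the same way.

We have $\mathbb E\xi_k-q(y-g_k)=(1-\varpi)(\xi-q(y-g))$. Summation by parts and concentration give a realization in which all $\xi_k$ are good and each modified strip has at most $C\varepsilon^{-2}|g-g'|$ flips. By (G1), such a strip initially has at least $c\varepsilon^{-2}|g-g'|$ discrepancies. Join successive $\xi_k$, and then the last one to $\xi'$, lexicographically. ∎

By (2.4), a flip at $(x',y)$ changes $h(x)$ by at most $C\varepsilon S_1(x,x')$. Lemma 4.1 therefore gives
$$\int|h(\xi)-h(\xi')|\,dx\le C\varepsilon^2|\xi-\xi'|.\tag{4.1}$$

### 4.2. The effect of one particle in total variation

**Lemma 4.2.** *For every configuration $\eta$ and every site $z$, $\|\delta_\eta P_1-\delta_{\eta^z}P_1\|_{TV}\lesssim\varepsilon$.*

*Proof.* Suppose $\eta_z=1$, and put $\eta'=\eta^z$ and $s=\mathfrak l^{-2}$. Run both processes in the same stirring construction. By (AT), we may split the Glauber marks into three independent families: resets to $1$ and resets to $0$, each at a rate $c_0>0$, and ordinary marks. A reset *touches* only the stirring line at its site. An ordinary mark touches every line in its interaction range.

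Let $\gamma$ be the line starting from $z$. For $u\in[s,2s]$ and an edge $e$ at $\gamma_{u-}$, let $\gamma'$ be the line at the other end of $e$. For $u'\in[u-s,u]$, call $(u,e,u')$ *admissible* if $\gamma$ is untouched on $[0,u]$ and $\gamma'$ is untouched on $(u',u]$. Its *type* is the value on $\gamma'$ just before $u'$, which is the same in both processes.

Let $X_i$ be the fraction of triples that are admissible of type $i$, when $u,e,u'$ are chosen uniformly. Then $X=X_0+X_1\in[0,1]$ and $\mathbb E(1-X)\le Cs$.

Given an admissible triple of type $0$, insert a reset to $1$ on $\gamma'$ at time $u'$, and an exchange on $e$ at time $u$. From time $u$ onwards, the process started from $\eta'$ with these extra marks coincides with the process started from $\eta$ without them. The Mecke formula gives, for $|F|\le1$,
$$\mathbb E[X_0F(\eta_{2s})]=\mathbb E[\tilde X_0F(\eta'_{2s})].$$
Here $\tilde X_0$ is obtained from $X_0$ by replacing $du$ with $\varepsilon^2$ times the counting measure of exchanges on $e$, and $du'$ with $c_0^{-1}$ times the counting measure of resets to $1$ on $\gamma'$.

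We claim that $\mathbb E(\tilde X_0-X_0)^2\lesssim\varepsilon^2$. First compensate the exchanges. The integrand is predictable, and at most one reset is admissible for given $(u,e)$. The error therefore has variance $O_*(\varepsilon^4\cdot\varepsilon^{-2})$.

Next condition on all marks except the resets to $1$ off $\gamma$, and compensate those resets. The error is a Poisson Skorokhod integral of a field $\varphi_a$. Its second moment is
$$\mathbb E\int\varphi_a^2+\mathbb E\iint D_a\varphi_b\,D_b\varphi_a ,$$
where $D_a$ is the change caused by adding a mark at $a$ [La]. A later mark affects the value at an earlier mark only if the two lie on the same line. Moreover $\varphi_a\lesssim T(\gamma')$, where $T(\gamma')$ is the time that the line of $a$ spends next to $\gamma$. The second moment is thus
$$\lesssim\mathbb E\sum_{\gamma'}T(\gamma')^2\le C\iint_{[0,2s]^2}\frac{\varepsilon^2\,du_1du_2}{\varepsilon^2+|u_1-u_2|}\lesssim\varepsilon^2 .$$
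This proves the claim.

Type $1$ is symmetric, with resets to $0$ and the two processes interchanged. Hence $\mathbb E[X\{F(\eta_{2s})-F(\eta'_{2s})\}]\lesssim\varepsilon$.

Let $\mathsf d(t)$ be the supremum of $|P_tF(\eta)-P_tF(\eta^z)|$ over $\eta$, $z$ and $|F|\le1$. The number of discrepancies has bounded second moment. Applying the last estimate to $P_tF$ gives
$$\mathsf d(t+2s)\le\mathsf d(t)\,\mathbb E[(1-X)|\eta_{2s}-\eta'_{2s}|]+O_*(\varepsilon)\le C\sqrt s\,\mathsf d(t)+O_*(\varepsilon).$$
Iterate this $\lfloor1/(2s)\rfloor$ times. ∎

### 4.3. Discrepancies in the bulk

**Lemma 4.3.** *Couple two good configurations whose heights at $x_0$ differ by at most $1$. At time $\lceil\mathfrak l^3\rceil$, w.o.p. all discrepancies in the strip at $x_0$ lie within $\mathfrak l^{11}$ of the front.*

*Proof.* Consider first one flip at a site $z$, at distance at least $\mathfrak l^{10}/2$ from the front. Let $F$ count the particles within distance $\mathfrak l^4$ of $z$. By (3.7), $P_{t_1}F$ is constant up to $O_*(\varepsilon^{-2/3})$ on the configurations reached w.o.p. at time $1$. By monotonicity, finite speed and Lemma 4.2, the expected number of discrepancies at time $t_1+1$ is $O_*(\varepsilon^{1/3})$.

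Flip the surviving discrepancies in lexicographic order and repeat. After boundedly many rounds the expectation is $O(\varepsilon^D)$.

For a general pair, use Lemma 4.1. Any final discrepancy is a discrepancy between the evolutions of two consecutive configurations of the chain. Flips far from the front die out, and the others cannot travel far. ∎

### 4.4. Annihilation

Partition $\Lambda$ into squares $B$ of side about $\mathfrak l^{-2}$. For a coupled pair, put
$$\mathcal N_t(z)=\varepsilon^2\sum_{z'}e^{-|z-z'|}\,\mathbb E|\eta_t(z')-\eta_t'(z')|,\qquad
\mathcal D_t(z)=\varepsilon^2\sum_Be^{-\mathrm{dist}(z,B)}\,\mathbb E|\langle1_B,\eta_t-\eta'_t\rangle| .$$

**Lemma 4.4.** *Allow the birth rate of one copy to be changed by at most $\beta$. For $t\ge1$, up to a negligible term,*
$$\mathcal N_t(z)\lesssim\sup_{t-1\le s\le t}\mathcal D_s(z)+\beta .$$

*Proof.* In the coupled process, discrepancies move as stirring lines, except that opposite neighbours annihilate instead of exchanging. At time $s$, match as many opposite discrepancies as possible within each square. The weighted expected number of pairs is at least $(\mathcal N_s-\mathcal D_s)/2$.

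Let $\vartheta=\mathfrak l^{-4}$. Two lines starting in one square spend an expected time at least $c\varepsilon^2$ as neighbours within time $\vartheta$. From any starting points, this expected time is at most $C\varepsilon^2\mathfrak l$. By the strong Markov property, they exchange with each other with probability at least $c/\mathfrak l$. On that event at least one discrepancy of the pair has disappeared.

Motion and Glauber marks increase the weighted count by at most $C\vartheta(\mathcal N_s+\beta)$. Hence, up to a negligible term,
$$\mathcal N_{s+\vartheta}\le(1+C\vartheta)\mathcal N_s+C\vartheta\beta-\frac c{\mathfrak l}(\mathcal N_s-\mathcal D_s).$$
Iterate this over one unit of time. ∎

## 5. A Boltzmann–Gibbs principle: Proof of Theorem 2.2

A function is *$\ell$-local* at an interval $J$ if flips of good configurations at horizontal distance more than $\ell\mathfrak l^C$ from $J$ change it negligibly. By Lemma 4.1, on any $\mathcal G(A)$ it then agrees, up to a negligible error, with a function of the sites over a neighbourhood of $J$ of width $O_*(\ell)$. A function is *even* if it is invariant under $x\mapsto-x$.

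For $y_0\in\varepsilon\mathbb Z$, let $\eta^{[y_0]}$ be the configuration with constant rows obtained by rounding the partial sums of $q(y-y_0)$, starting from $y_0$. It is good and even, and its height is constant. These configurations are vertical translates of one another.

**Theorem 5.1 (Boltzmann–Gibbs principle).** *Let $\ell=M^j$ with $M^{40}\le\ell<L_*$. Let $F$ be even, $\ell$-local at $0$, polynomially bounded in $\varepsilon^{-1}$, and $O_*(1)$ on good configurations. For good $\eta$ and integer $t\le M^2\ell^2$, there is a level $y_0$ such that*
$$P_tF(\eta)=P_tF(\eta^{[y_0]})+O_*\big((1+t/\ell^2)^{-1/2}\big).$$

In our applications, $F$ is the expectation of a function of height increments. By finite speed, $P_tF(\eta^{[y_0]})$ is then independent of $y_0$, up to a negligible error.

Put $\mathfrak s(\ell)=\varepsilon^{-2}\ell\,\psi(\ell)$. This is the number of particles in a typical height fluctuation of length $\ell$. We prove the following five statements by induction on $\ell=M^j\le L_*$, for all good $\eta$ and all $z$. Here $T=\ell^2$, and $\eta^z_t$ is the coupled process started from $\eta^z$.

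- **(I)** The configuration $\eta_t$ is good w.o.p. for $t\le T$.
- **(II)** For $t\le T$, w.o.p. the discrepancies between $\eta_t$ and $\eta^z_t$ lie within horizontal distance $O_*(\ell)$ of $z$.
- **(III)** $\mathbb E|\eta_T-\eta_T^z|\lesssim1$.
- **(IV)** $\|\delta_\eta P_T-\delta_{\eta^z}P_T\|_{TV}\lesssim1/\mathfrak s(\ell)$.
- **(V)** For some constant $\bar r\lesssim\varepsilon^2$, we have $P_tr(\eta)-\bar r\lesssim M^{40}\varepsilon^2(1+t)^{-1/2}$ for integer $t\le T$.

For $\ell=1$, these follow from finite speed and Lemmas 3.3, 3.4 and 4.2. Assume them at scale $\ell$, and put $L=M\ell$, $T'=L^2$ and $\bar v=v+\bar r$. Throughout, $\psi(L)\le M^{-600}$.

We will use the following consequence of (II), (IV) and Lemma 4.1. Let $|F|\le1$, let $F$ be $\ell$-local at $J$, and let $\xi,\xi'$ be good. Then, up to a negligible term,
$$P_TF(\xi)-P_TF(\xi')\lesssim\frac{\#\{\text{discrepancies within }\ell\mathfrak l^C\text{ of }J\}}{\mathfrak s(\ell)}.\tag{5.1}$$

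### 5.1. Persistence of goodness

Stop at the first integer time at which the process leaves $\mathcal G(A_1)$. Let $\phi_k$ be deterministic weights on $\mathbb X$ with $\|\phi_k\|_1\le1$. We claim that over any $m$ consecutive times up to $T'$, before stopping,
$$\sum_k\langle\phi_k,r_k-\bar r\rangle\lesssim M^{41}\varepsilon^2\sqrt m.\tag{5.2}$$

Telescope $r_k$ through its conditional expectations at lags $0,1,2,4,\dots$, ending at a lag in $(T/2,T]$. Negative conditioning times are replaced by $0$. By (I) and (V), the difference ending at lag $2^i$ is $O_*(M^{40}\varepsilon^22^{-i/2})$ whenever the configuration at the earlier time lies in $\mathcal G(A_1)$.

These differences form a martingale along each residue class modulo $2^i$. By Azuma's inequality, their total is $O_*(M^{40}\varepsilon^22^{-i/2}\sqrt{2^im})$. The final conditional expectations contribute
$$\lesssim M^{40}\varepsilon^2\sum_k(1+k\wedge T)^{-1/2}\lesssim M^{41}\varepsilon^2\sqrt m .$$
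This proves (5.2).

Sum (3.8) against the heat kernel. By Lemma 3.4(a), the terms $\mathfrak n_k$ contribute $O_*(\varepsilon^{4/3}t^{1/4})$. We obtain (2.7) for $t\le T'$, before stopping.

Now consider the increment of $h_t-S_th_0$ over a distance $d$.

- By (2.6), $\mathfrak N$ contributes at most $\mathfrak l^C\varepsilon\sqrt{1+d}$, with $C$ universal.
- The terms $\mathfrak n_k$ contribute $O_*(\varepsilon^{4/3}\sqrt{1+d})$.
- At lags of order $m$, the difference of the kernels has $\ell^1$ norm at most $C(1\wedge d/\sqrt m)$. Applying (5.2) on dyadic ranges, the drift contributes $O_*(M^{41}\varepsilon^2\{(1+d)\wedge L\})$.

The last two bounds are smaller than $w(1+d)$ by a power of $\varepsilon$. So $h_t$ satisfies (G2) with an exponent independent of $A_1$. By Lemma 3.3(c), the same holds for (G1) when $t\ge t_1$. Lemma 3.3(a) covers earlier times and noninteger times.

For large $A_1$, stopping therefore has negligible probability. This proves (I) and (2.7) up to time $T'$.

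### 5.2. Steering by a weak field

Let $b_s(x)$ be deterministic. We say that a process runs *with field $b$* if $b_s(x)1\{|y-y_0-\bar vs|\le\mathfrak l^2\}$ is added to its birth rate. Put
$$\mathrm{cost}(b)=\mathfrak l^2\varepsilon^{-2}\iint b^2\,dx\,ds,\qquad\mu=\int p(1-q)\,dy>0 .$$
The likelihood ratio is the stochastic exponential of a martingale $\mathcal W_b$, which is linear in $b$ and has bracket at most $C\,\mathrm{cost}(b)$. When $\mathrm{cost}(b)\le1$, the Itô isometry gives
$$\Big\|\frac{d\mathbb P^b}{d\mathbb P}-1\Big\|_{L^2}\le C\,\mathrm{cost}(b)^{1/2},\qquad
\Big\|\frac{d\mathbb P^b}{d\mathbb P}-1-\mathcal W_b\Big\|_{L^2}\le C\,\mathrm{cost}(b).\tag{5.3}$$
In particular, statements that hold w.o.p. remain true with the field.

**Lemma 5.2.** *Let $\eta,\eta'$ be good, with both heights at $x_0$ within $O_*(\psi(L))$ of $y_0$. Let $t$ be an integer in $[\mathfrak l^4,T']$. Run $\eta$ with field $b$ and $\eta'$ without a field. Assume the following.*

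1. *We have $\mathrm{cost}(b)\le1$. The field is supported within $O_*(L)$ of $x_0$ and vanishes after time $t-\mathfrak l^4$. Both $b$ and its spatial Lipschitz constant are $O_*(\psi(L)/T)$.*
2. *Either $\ell\ge M^{40}$, or each unit square within horizontal distance $L\mathfrak l^3$ of $x_0$ initially contains $O_*(\varepsilon^{-3/2})$ discrepancies.*

*Put*
$$V_s=S_{s-1}(h(\eta)-h(\eta'))+\mu\int_0^sS_{s-s'}b_{s'}\,ds' .$$
*Then the expected number of discrepancies at time $t$ in the strip at $x_0$ is*
$$\lesssim\varepsilon^{-2}\Big(\sup_{t-1\le s\le t,\ |x-x_0|\le\mathfrak l^3}|V_s(x)|+M^{-20}\psi(\ell)\Big).$$

*Proof.* By Section 5.1, both processes stay good. Within distance $O_*(L)$ of $x_0$, their heights are $y_0+\bar vs+O_*(\psi(L))$. So (G1) and Lemma 4.4 give $\mathcal N_s\lesssim\psi(L)$ there for $s\ge1$. For $s\le1$ and within distance $L\mathfrak l^2$, we have $\mathcal N_s\lesssim\nu+\psi(L)$. Here $\nu=1$ or $\nu=\varepsilon^{1/2}$, according to the two cases in assumption 2.

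Subtract the two equations (3.8), and write $u_k=h_k-h'_k$. By (G1), the field gives $\mathfrak m_k$ the drift
$$\mu\int_k^{k+1}S_{k+2-s}b_s\,ds+O_*(\varepsilon\|b\|_\infty).$$

After removing this drift, consider the difference of the two martingales. A common jump contributes only through the difference of the kernels, which has relative size $|u_k|$. Every other jump requires a discrepancy within the interaction range, or is caused by the field. In expectation, (2.6) therefore improves by a factor $O_*(\sup\mathcal N_s+\psi(L))$.

Take $k=t-2t_1$. Using also (5.2), we obtain, for $|x-x_0|\lesssim1$,
$$\mathbb E|u_k(x)-V_{k+1}(x)|\lesssim M^{41}\varepsilon^2L+\varepsilon^{4/3}L^{1/2}+\varepsilon M^2\psi(L)+\varepsilon\sqrt{L\psi(L)}+\varepsilon\sqrt\nu\lesssim M^{-20}\psi(\ell).\tag{5.4}$$

Condition on $\mathcal F_k$, and let $s\in[t-1,t]$. Suppose first that $|u_k(x_0)|\le\varepsilon^{2/3}$. Linearize both processes around the same wave. For a square $B$ near the strip, (3.2) and (3.7) give
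$$\varepsilon^2\langle1_B,\eta_s-\eta_s'\rangle=-\varepsilon^2\langle1_B,q'S_{s-k-1}u_k\rangle+\text{martingale}+O_*(\varepsilon^{4/3}).$$
Only jumps that are not common to both copies enter this martingale, so its $L^2$ norm is $O_*(\varepsilon\sqrt{\psi(L)})$.

Suppose instead that $|u_k(x_0)|>\varepsilon^{2/3}$. By (G2), $u_k$ is constant near $x_0$ up to a factor $1+o(1)$. By (G1), the left side above is then $O_*(|S_{s-k-1}u_k(x_0)|)$.

Since $S_{s-k-1}V_{k+1}=V_s$, (5.4) gives $\mathcal D_s\lesssim\sup|V_s|+M^{-20}\psi(\ell)$ along the strip. Lemma 4.4 gives the same bound for $\mathcal N_t$. By Lemma 4.3, only $O_*(1)$ unit squares of the strip contribute. ∎

### 5.3. Locality at the next scale

Let $|F|\le1$, and let $F$ depend only on the sites over an interval $J$ with $|J|\lesssim L$. Let $J^+$ be $J$ enlarged by $L\mathfrak l^C$. If two good configurations agree over $J^+$, then
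$$P_{iT}F(\eta)-P_{iT}F(\eta')\lesssim M^{-19},\qquad1\le i\le M^2 .$$
Indeed, apply Lemma 5.2 with $b=0$ at time $(i-1)T$, in each of the $O_*(L)$ strips counted in (5.1). The function $V$ is negligible there. If $(i-1)T<\mathfrak l^4$, use finite speed instead.

Fix a precision $\varepsilon^D$. Choose $A<A_1<A_2$ so that, up to time $T'$ and with that precision, the process stays in $\mathcal G(A_1)$ when started from $\mathcal G(A)$, and in $\mathcal G(A_2)$ when started from $\mathcal G(A_1)$. There are functions $|F_i|\le1$ of the sites over $J^+$, with $F_0=F$, such that $|P_{iT}F-F_i|\le M^{-10}$ on $\mathcal G(A_2)$.

By (II), on $\mathcal G(A_1)$ the function $P_TF_{i-1}-F_i$ agrees, up to a negligible error, with a function $E_i$. This $E_i$ depends only on the sites over $J^+$ enlarged by $O_*(\ell)$, and satisfies $|E_i|\le3M^{-10}$. On $\mathcal G(A)$, up to a negligible error,
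$$P_{iT}F=F_i+\sum_{i'=1}^iP_{(i-i')T}E_{i'} .$$

The norms of the $E_{i'}$ sum to at most $3M^{-8}$. Apply the same decomposition to each of them, and repeat boundedly many times. The remainder becomes $O(\varepsilon^D)$, while the interval grows by $O_*(L)$. Hence $P_{iT}F$ is $L$-local at $J$.

By (II), this applies to $F(\eta)=\mathbb E_\eta\eta_{t'}(z')$ with $t'\le T$. By monotonicity, the probability of a discrepancy at $z'$ equals the difference of the two means. This proves (II) at scale $L$.

### 5.4. The number of discrepancies at the next scale

Let $z=(x_z,y_z)$, and let $J$ be the interval of radius $L\mathfrak l^C$ around $x_z$. Let $Y$ count the particles over $J$ within vertical distance $\mathfrak l^{12}$ of $h(\eta)(x_z)+\bar vT'$. By monotonicity, Section 5.3 and Lemma 4.3,
$$\mathbb E|\eta_{T'}-\eta^z_{T'}|=|P_{T'}Y(\eta)-P_{T'}Y(\eta^z)|,$$
up to a negligible error.

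Use (3.7) over the last $t_1$ units of time, and (2.7) before that. For the configurations $\xi$ reached w.o.p. at time $T$, we get
$$P_{T'-T}Y(\xi)=\text{const}+(\alpha_+-\alpha_-)\varepsilon^{-2}\int_JS_{T'-T-1}h(\xi)\,dx+O_*\big(\varepsilon^{-2}L(\varepsilon^{4/3}L^{1/2}+M^{41}\varepsilon^2L)\big).$$
The error is $O_*(\mathfrak s(\ell))$. By (IV), it contributes $O_*(1)$ to the difference. By (4.1) and (III), so does the main term. This proves (III) at scale $L$.

### 5.5. Total variation at the next scale

Let $|F|\le1$ be arbitrary, and put $\hat F=P_{T'-T}F$. Let $\xi,\xi'$ be good and agree outside an interval $J$ with $|J|\lesssim\ell$. We claim that
$$\hat F(\xi)-\hat F(\xi')\lesssim\frac{|\xi-\xi'|}{\mathfrak s(L)}+M^{-19}.\tag{5.5}$$

Put $t=T'-2T$ and $I=[t/4,t/2]$. Run $\xi$ with the field
$$b_s=-\frac{1_I(s)}{\mu|I|}\,S_{s-1}(h(\xi)-h(\xi')),$$
with its negligible tails removed. By (4.1), $\mathrm{cost}(b)\lesssim|\xi-\xi'|^2/\mathfrak s(L)^2$. We may assume that $\mathrm{cost}(b)\le1$ and $|\xi-\xi'|\le\mathfrak s(L)$, since (5.5) is otherwise trivial. If $\ell<M^{40}$, then $\mathfrak s(L)\le\varepsilon^{-3/2}$. So Lemma 5.2 applies, and $V_s$ is negligible for $s\ge t/2$.

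At time $t$, w.o.p. there are no discrepancies beyond distance $O_*(L)$ from $J$. To see this, apply Section 5.3 to each flip of the chain from Lemma 4.1, and to each flip created or suppressed by the field.

The expected total number of discrepancies is therefore $O_*(M^{-19}\mathfrak s(\ell))$. Apply (IV) over the remaining time $T$, and remove the field by (5.3). This proves (5.5).

Now choose $J$ to contain w.o.p. the discrepancies between $\eta_T$ and $\eta_T^z$. For $A$ and then $C$ large, define on $\mathcal G(A)$
$$\tilde F(\xi)=\min\Big\{\hat F(\xi')+\frac{\mathfrak l^C|\xi-\xi'|}{\mathfrak s(L)}:\ \xi'\in\mathcal G(A),\ \xi'=\xi\text{ outside }J\Big\}.$$
This function has Lipschitz constant $\mathfrak l^C/\mathfrak s(L)$ for changes over $J$. By (5.5), $\hat F-\tilde F\lesssim M^{-19}$. Apply (III) to $\tilde F$ and (IV) to $\hat F-\tilde F$. We obtain
$$P_{T'}F(\eta)-P_{T'}F(\eta^z)\lesssim\frac1{\mathfrak s(L)}+\frac{M^{-19}}{\mathfrak s(\ell)}\lesssim\frac1{\mathfrak s(L)}.$$
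This is (IV) at scale $L$.

### 5.6. Proof of Theorem 5.1 at scale $\ell$, and completion of the induction

After truncation and normalization, assume $|F|\le1$. We may also assume $t\ge5T$. Put $t'=t-T$. Choose $y_0$ so that $u=h(\eta^{[y_0]})-h(\eta)$ satisfies $|S_{t'}u(0)|\le\varepsilon$. By (G2) and Taylor's formula, for $|x|\lesssim\ell$ and $s\in[t'-1,t']$,
$$S_{s-1}u(x)=\kappa x+O_*(\varepsilon+\varepsilon\ell^2t^{-3/4}),\qquad\kappa\lesssim\varepsilon t^{-1/4}.$$

Let $\chi$ be odd and $1$-Lipschitz, equal to $x$ for $|x|\le\ell\mathfrak l^{C'}$, and zero beyond twice that distance. Take $C'$ large compared with the exponent in (5.1). Run $\eta^{[y_0]}$ with the field
$$b_s=-\frac{\kappa\chi}{\mu T}\,1_{[t'-2T,\,t'-T]}(s).$$
Its cost is $O_*((T/t)^{1/2})$. If the cost exceeds $1$, there is nothing to prove.

This field cancels $\kappa x$ on the relevant interval. Lemma 5.2 and (5.1) give
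$$P_tF(\eta)-\mathbb E^b_{\eta^{[y_0]}}F(\eta_t)\lesssim\ell^{-1/2}+(T/t)^{3/4}+M^{-20}\lesssim(T/t)^{1/2}.$$
Both $F$ and the unperturbed law from $\eta^{[y_0]}$ are even, while $\mathcal W_b$ is odd. So $\mathbb E[F(\eta_t)\mathcal W_b]=0$. By (5.3), removing the field changes the expectation by $O(\mathrm{cost}(b))$. This proves Theorem 5.1 at scale $\ell$.

If $\ell<M^{40}$, then (V) at scale $L$ follows from $r\lesssim\varepsilon^2$ and (I). Otherwise, apply Theorem 5.1 to
$$F=\frac{\ell\,(P_Tr-\bar r)}{M^{40}\varepsilon^2}.$$
This function is even by (SY), and $\ell$-local by (II). For every integer $t\le T'$, we find that $P_tr$ is constant on good configurations up to $O_*(M^{40}\varepsilon^2(1+t)^{-1/2})$. By (I) and the semigroup property, all these constants may be replaced by $P_{T'}r(\eta^{[0]})$. This proves (V) and completes the induction.

**Proof of Theorem 2.2.** Goodness and (2.7) were proved in Section 5.1. There we also showed that $h_t-S_th_0$ satisfies (G2) with a universal exponent. Under (2.8), $S_th_0$ satisfies (G2) with exponent $A'+1$ for $t\ge T_*/2$. The last assertion now follows from Lemma 3.3(c), applied at time $T_*-t_1$. ∎

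## 6. The Cole–Hopf transform: Proof of Theorem 2.3

For integer $t\le T_*$, define
$$Y_t=\frac1\lambda\Big(\frac{e^{\lambda(h_t-\bar vt)}}{S_te^{\lambda h_0}}-1\Big),\qquad R_t(\eta)=\mathbb E_\eta Y_t(0).$$
For $\lambda=0$, we mean $Y_t=h_t-\bar vt-S_th_0$, and the formulas below are read in the same limiting sense. We truncate $Y_t$ to $[-1,1]$, which changes nothing w.o.p. By Theorem 2.2 and (G2),
$$Y_t=\mathfrak N_t+O_*(\varepsilon^{4/3}t^{1/4}+M^{41}\varepsilon^2t^{1/2}).\tag{6.1}$$
By Lemma 3.4, $R_1\lesssim\varepsilon^2$. Below, "const" denotes a number that does not depend on the good initial configuration.

### 6.1. Cancellation of the quadratic term

**Lemma 6.1.** *For good $\eta$ and integer $t\in[\mathfrak l^3,T_*]$, we have $P_tR_1(\eta)=\mathrm{const}+O_*(\varepsilon^{7/3})$.*

*Proof.* By persistence of goodness, it suffices to take $t=\lceil\mathfrak l^3\rceil$. Choose $y_0\in\varepsilon\mathbb Z$ within $\varepsilon$ of $h(\eta)(0)$. By (3.2), with $\zeta=a-a\tilde a$,
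$$P_tR_1=\mathbb E(\zeta_{t+1}-S_1\zeta_t)(0)+\text{const}+O_*(\varepsilon^3).$$
The denominator $1+\lambda S_1\zeta_t$ has been dropped, because the conditional mean of the numerator is $O_*(\varepsilon^2)$. By (3.9), it remains to show that the quantities
$$\mathbb E[a_s\tilde a_s](x)\quad(|x|\lesssim1)\qquad\text{and}\qquad\mathbb E\langle\Theta_s,\hat G_s\rangle$$
are constant up to $O_*(\varepsilon^{7/3})$ for $s\in[t,t+1]$. Here $\Theta_s=\varepsilon S_{t+2-s}(0,\cdot)p_s$.

Condition on $\mathcal F_{s-1}$, and let $U$ be the solution at time $1$ of the discrete PDE started from $\eta_{s-1}$. By Lemma 3.2(a,b) and Duhamel's formula, $U-q_s=Q_{s-1,s}\omega_{s-1}+O_*(\varepsilon^2)$. Hence
$$\mathbb E[\langle\Theta_s,\hat G_s\rangle\mid\mathcal F_{s-1}]=\tfrac12\langle\Theta_s,f''(q_s)(Q_{s-1,s}\omega_{s-1})^2\rangle+\mathcal C_s(\eta_{s-1})+O_*(\varepsilon^3).$$
By Lemma 3.2(c), $\partial_z\mathcal C_s\lesssim\varepsilon^4$, and this derivative is negligible outside a region of diameter $O_*(1)$.

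Couple $\eta$ with $\eta^{[y_0]}$. By (G1) and Lemma 4.4, the expected number of discrepancies in that region at time $s-1$ is $O_*(\varepsilon^{-1})$. Thus $\mathbb E\,\mathcal C_s(\eta_{s-1})=\text{const}+O_*(\varepsilon^3)$.

The remaining terms are quadratic in linear functionals of $\omega$. By (3.7), each such functional is a sum of three parts: a deterministic part of size $O_*(\varepsilon)$, a martingale of size $O_*(\varepsilon)$, and an error $O_*(\varepsilon^{4/3})$. By (2.5) and Lemma 3.2(a,b), the covariances of the martingales are constant up to $O_*(\varepsilon^3)$. The cross terms with the deterministic parts have mean zero.

The deterministic part of the field has the form $-q_s'(y)H(x)$. It contributes nothing to $\tilde a$, because $\int(p'-\lambda p)q'=0$. It contributes nothing to the term with $f''$, because $\int pf''(q)q'^2=0$. Both identities follow from (2.2). ∎

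### 6.2. Propagation to the scale $L_*$

We first record a composition rule. Let $JT\le T_*$, and write $\psi=\psi(\sqrt{JT})$. Suppose that, on good configurations,
$$R_T=c+O_*(\delta),\qquad Jc\lesssim\psi,\qquad P_{jT}R_T=\text{const}_j+O_*(\delta_j)\quad(j<J).$$
Then
$$R_{JT}=\text{const}+O_*\Big(\sum_{j<J}\delta_j+J\delta\psi\Big).\tag{6.2}$$

To prove this, put $\gamma=1+\lambda c$ and $W_j=\gamma^{-j}e^{\lambda(h_{jT}-\bar vjT)}$. Let $Y^{(j)}$ be the variable $Y_T$ for the $j$-th block. Then
$$W_J=S_{JT}W_0+\frac\lambda\gamma\sum_{j<J}S_{(J-1-j)T}\big[(S_TW_j)(Y^{(j)}-c)\big].$$
Stop the sum if the estimates of Theorem 2.2 fail, which has negligible probability. Taking conditional expectations replaces $Y^{(j)}$ by a translate of $R_T(\eta_{jT})$.

By (6.1), $S_TW_j=(1+O_*(\psi))S_{(j+1)T}W_0$. After division by $S_{JT}W_0$, the expectation of the $j$-th term is therefore a weighted average of horizontal translates of $P_{jT}(R_T-c)$, up to $O_*(\delta\psi)$. This proves (6.2).

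Let $\ell_1=M^{2000}\sim\varepsilon^{-1/6}$. We claim that
$$R_{\ell^2}=c_\ell+O_*(\varepsilon^2\ell/\ell_1),\qquad\ell=M^j\in[\ell_1,L_*].\tag{6.3}$$

For $\ell=\ell_1$, use (6.2) with $T=1$, $J=\ell_1^2$, $c=0$ and $\delta=\varepsilon^2$. By Lemma 6.1, the error is
$$\lesssim\varepsilon^2+\varepsilon^{7/3}\ell_1^2+\varepsilon^2\ell_1^2\psi(\ell_1)\lesssim\varepsilon^2 .$$

Suppose that (6.3) holds at scale $\ell$, and put $\delta=\varepsilon^2\ell/\ell_1$. By (6.1), $M^2c_\ell\lesssim\psi(\ell)$. The function $(R_{\ell^2}-c_\ell)/\delta$ is even, and it is $\ell$-local by (II). Theorem 5.1 therefore allows $\delta_j=\delta(1+j)^{-1/2}$ in (6.2), with $J=M^2$. The resulting error is
$$\lesssim M\delta+M^2\psi(M\ell)\,\delta\lesssim M\delta .$$
This proves (6.3).

Finally, put $c=c_{L_*}$ and $\gamma=1+\lambda c$. Define
$$v_\varepsilon=\bar v+\frac{\log\gamma}{\lambda T_*},\qquad\mathfrak d=\frac{\mathbb EY_{T_*}-c}\gamma,\qquad\mathfrak e=\frac{Y_{T_*}-\mathbb EY_{T_*}}\gamma-\mathfrak N_{T_*}.$$
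The identity in Theorem 2.3 holds by definition. Equations (6.3) and (6.1) give the bounds on $\mathfrak d$, $\mathfrak e$ and $v_\varepsilon$.

For the covariances, decompose $\mathfrak e(x)$ into its martingale increments over unit times. By (II) and finite speed, given the past, each increment depends, up to a negligible error, only on marks within horizontal distance $O_*(L_*)$ of $x$. Increments at distant points are thus conditionally independent up to negligible errors, and increments at different times are orthogonal. ∎
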